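\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\title{\bf Stable Ergodicity of All Ergodic Toral Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every ergodic automorphism of the $N$-dimensional torus is stably ergodic, which answers a question of Hirsch, Pugh and Shub. The perturbations need only be of class $\cC^{1+\alpha}$ and small in the $\cC^1$ topology.

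The earlier results, due to Rodriguez Hertz and to Argentieri and Ulliana, need a two dimensional center and perturbations that are small in $\cC^5$ or $\cC^{22}$. The proof combines a quantitative minimality criterion with a zero-one law, and does not use KAM theory.
\end{abstract}

\section{Introduction}

A matrix $A\in GL(N,\Z)$ acts on $\T^N=\R^N/\Z^N$ as a volume preserving diffeomorphism, for which we use the same letter. This map is ergodic exactly when no eigenvalue of $A$ is a root of unity \cite{Halmos}, and in that case it is even Bernoulli \cite{Katznelson}. These facts are proved by harmonic analysis, which gives no information on the nonlinear maps near $A$. The subject of this paper is the following question, which goes back to the 1977 book of Hirsch, Pugh and Shub \cite{HPS}.

\begin{question}\label{q}
Is every ergodic linear automorphism of $\T^N$ stably ergodic?
\end{question}

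Let $\cC^k_{\rm vol}$ be the space of volume preserving $\cC^k$ diffeomorphisms of $\T^N$. One says that $A$ is stably ergodic in $\cC^k_{\rm vol}$ if it has a neighborhood in this space that consists of ergodic maps. The property gets stronger as $k$ decreases. The goal set in \cite{AU} is $k=1+\alpha$, the regularity that the Hopf argument already requires for hyperbolic matrices.

Grouping the eigenvalues of $A$ according to whether their modulus is smaller than, equal to or larger than $1$, we get an invariant splitting
\[
\R^N=E^s\oplus E^c\oplus E^u .
\]
If $A$ is ergodic, then $E^s$ and $E^u$ are nontrivial by Kronecker's theorem. When $E^c=\{0\}$, Question \ref{q} is answered by Anosov's theorem \cite{Anosov}. Otherwise $A$ is only partially hyperbolic.

The study of stable ergodicity for partially hyperbolic maps began with Grayson, Pugh and Shub \cite{GPS}. In the program of Pugh and Shub \cite{PS} it rests on accessibility, that is, on joining points by chains of stable and unstable leaves. Burns and Wilkinson \cite{BW} showed that, under a bunching condition, a measurable version of this property, called essential accessibility, is enough for ergodicity. Brown \cite{Brown} completed the extension of their theorem to $\cC^{1+\alpha}$ maps. An ergodic automorphism with nontrivial center is essentially accessible, but each of its accessibility classes has zero volume. The difficulty is to show that this fragile looking property persists.

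The first result of this kind is due to Rodriguez Hertz \cite{RH}. He assumed that $\dim E^c=2$ and that all powers of $A$ have irreducible characteristic polynomial. He obtained stable ergodicity in $\cC^5_{\rm vol}$ for $N\ge6$ and in $\cC^{22}_{\rm vol}$ for $N=4$. Argentieri and Ulliana \cite{AU} removed the algebraic assumption: every ergodic $A$ with $\dim E^c=2$ is stably ergodic in $\cC^{22}_{\rm vol}$. In the same setting, Petkovi\'c \cite{Petkovic} showed that a perturbation is either accessible or topologically conjugate to $A$. These works use the topology of the plane to describe the accessibility classes, and KAM theory to treat the case in which the classes are not open. The first tool restricts the dimension of the center, and the second one the regularity.

We remove both restrictions.

\begin{theorem}\label{main}
Let $A$ be any ergodic linear automorphism of $\T^N$ and let $\alpha\in(0,1)$. There is a $\cC^1$-neighborhood $\cU$ of $A$ such that every $\cC^{1+\alpha}$ diffeomorphism $f\in\cU$ is essentially accessible. If moreover $f$ preserves the volume, then it is ergodic and has the Kolmogorov property.
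\end{theorem}

In particular, the answer to Question \ref{q} is positive.

\begin{corollary}
Every ergodic linear automorphism of $\T^N$ is stably ergodic in $\cC^k_{\rm vol}$, for every $k>1$.
\end{corollary}

\begin{remark}
The first automorphisms not covered by \cite{RH,AU} appear on $\T^6$. One of them is the companion matrix of the Salem polynomial $x^6-x^4-x^3-x^2+1$, whose center has dimension four. Theorem \ref{main} also allows repeated eigenvalues and Jordan blocks in $E^c$, so $A|_{E^c}$ need not be an isometry for any norm.
\end{remark}

Let us comment on the hypotheses that are left. The neighborhood $\cU$ depends on $A$ and on $\alpha$, but no bound on the $\cC^{1+\alpha}$ norm of $f$ is imposed. We make no claim about the ergodicity of perturbations that are only $\cC^1$. For those we prove that all accessibility classes are dense, and that the volume preserving ones are transitive (Corollary \ref{C1}).

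\section{Background and Organization}

\subsection{Partial Hyperbolicity}\label{ph}

We only need partial hyperbolicity with constant rates. Let $0<\tau<\lambda<1<\mu<\lambda^{-1}$. A diffeomorphism $f$ of a closed Riemannian manifold is \emph{partially hyperbolic with rates} $(\tau,\lambda,\mu)$ if the tangent bundle has a $Df$-invariant splitting $E^s_f\oplus E^c_f\oplus E^u_f$ such that all unit vectors $v^*\in E^*_f$ satisfy
\[
\tau<|Df\,v^s|<\lambda,\qquad \mu^{-1}<|Df\,v^c|<\mu,\qquad \lambda^{-1}<|Df\,v^u|<\tau^{-1}.
\]
The bundles $E^s_f$ and $E^u_f$ are tangent to invariant foliations $W^s$ and $W^u$. A set is \emph{$su$-saturated} if it is a union of stable leaves and also a union of unstable leaves. The \emph{accessibility class} of a point is the smallest $su$-saturated set that contains it. The map $f$ is \emph{essentially accessible} if each measurable $su$-saturated set is null or has null complement.

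For $f$ of class $\cC^{1+\alpha}$ we use two classical facts.
\begin{itemize}
\item The foliations $W^s$ and $W^u$ are absolutely continuous: their holonomies between $\cC^1$ transversals preserve null sets (\cite{BP}, \cite[Chapter 8]{BaP}).
\item If $\alpha_0\in(0,\alpha)$ and $\lambda\mu<\tau^{\alpha_0}$, then $E^c_f$ is $\alpha_0$-H\"older continuous (\cite{HPS}; see \cite[Section 2]{Brown}).
\end{itemize}

Ergodicity will come from the following theorem.

\begin{theorem}[Burns--Wilkinson, Brown]\label{BWB}
Let $f$ be a volume preserving $\cC^{1+\alpha}$ diffeomorphism, partially hyperbolic with rates $(\tau,\lambda,\mu)$. Assume that, for some $\alpha_0\in(0,\alpha)$,
\[
\lambda\mu<\tau^{\alpha_0}\qquad\text{and}\qquad \mu^2\lambda^{\alpha\alpha_0}<1 .
\]
If $f$ is essentially accessible, then it is ergodic and has the Kolmogorov property.
\end{theorem}

This is the constant rate case of \cite[Theorem 4.1]{Brown}, which is the corrected form of \cite[Theorem 0.3]{BW}. The exponents called $\beta,\bar\theta,\theta$ in \cite{Brown} are here $\alpha,\alpha_0,\alpha\alpha_0$. For $\cC^2$ maps the statement is contained in \cite[Theorem 0.1]{BW}.

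\subsection{Lifts and Perturbations}\label{lifts}

From now on $A$ is a fixed ergodic automorphism. All our conclusions are classical when $A$ is hyperbolic, so we assume that $d=\dim E^c>0$. We write $v=v^s+v^c+v^u$ for the components of $v\in\R^N$, and we put $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$.

Fix Euclidean norms on $E^s$ and $E^u$, and numbers $0<\tau<\lambda<1$, such that $A|_{E^s}$ and $A^{-1}|_{E^u}$ send unit vectors to vectors with norm in $(\tau,\lambda)$. The size of the perturbation is governed by a parameter $\beta\in(0,1/10)$. We set
\[
\mu=\lambda^{-\beta}>1 .
\]
The spectrum of $A|_{E^c}$ lies on the unit circle, so there is a Euclidean norm on $E^c$ for which $\|A^{\pm1}|_{E^c}\|<\mu$. We give $\R^N$ the orthogonal sum of the three norms.

A diffeomorphism $f$ that is $\cC^1$-close to $A$ has a lift $F=A+G$ to $\R^N$, where $G$ is $\Z^N$-periodic and $\cC^1$-small. The map $F^{-1}-A^{-1}$ is periodic and $\cC^1$-small as well. We denote by $\cU_\beta$ a $\cC^1$-neighborhood of $A$, among all diffeomorphisms, so small that its elements are partially hyperbolic with rates $(\tau,\lambda,\mu)$ and satisfy Lemma \ref{foliations} below. In particular $F$ has invariant foliations $W^*$, for $*=s,c,u,cs,cu$. Unless otherwise stated, leaves are taken in $\R^N$. We write
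\[
W^c_r(x)=\{y\in W^c(x): |(y-x)^c|\le r\}.
\]

A \emph{leg} is a pair $(x,y)$ with $y\in W^s(x)$ or $y\in W^u(x)$. Its \emph{length} is $|(y-x)^s|$ in the first case and $|(y-x)^u|$ in the second. A \emph{$(K,L)$-path} from $x_0$ to $x_k$ is a sequence $x_0,\dots,x_k$, with $0\le k\le K$, in which each pair $(x_{i-1},x_i)$ is a leg of length at most $L$.

The letter $C$ stands for constants that may change from line to line. They may depend on $A$, $\alpha$, $\beta$ and $f$, but never on the points or on the length $L$ under consideration. The same applies to the threshold in the expression ``for $L$ large''.

\subsection{Plan of Proof and Structure of the Paper}

As in \cite{RH,AU}, the starting point is that holonomies along legs of length $L$ distort center leaves by at most a small power of $L$. This is played against Diophantine properties of $E^c$, whose exponents depend only on $A$. Unlike those papers, we never describe the accessibility classes.

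The first step is a quantitative form of the minimality criteria of \cite[Theorem 4.1]{RH} and \cite[Theorem 3]{AU}. It holds for any center dimension, and it needs neither an invariant volume nor more than one derivative.

\begin{theorem}\label{minimality}
There are $K\in\N$ and $a,\beta_0>0$, depending only on $A$, with the following property. Let $\beta\le\beta_0$ and $f\in\cU_\beta$. Then, for $L$ large and for all $x,y\in\R^N$, there is a $(K,L)$-path from $y$ to a point of $W^c_{L^{-a}}(x)+\Z^N$.
\end{theorem}

\begin{corollary}\label{C1}
If a $\cC^1$ diffeomorphism $f$ is sufficiently $\cC^1$-close to $A$, then all its accessibility classes are dense in $\T^N$. If $f$ also preserves the volume, then it is topologically transitive.
\end{corollary}

To prove Theorem \ref{minimality} we look at the points that can be reached from a small center disk or from its translates by a large box of lattice vectors. The box is chosen very close to $E^s\oplus E^u$. Sliding along stable and unstable leaves then compresses the reachable set into a small polyhedron in one center leaf, so this set carries little homology. On the other hand, an algebraic argument shows that a set with many translational symmetries and little homology projects onto the whole torus.

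The second step passes from density to measure. It is a statement of real analysis.

\begin{theorem}\label{zeroone}
Given $d\ge1$ and $\theta\in(0,1]$, there is $\eta=\eta(d,\theta)>0$ with the following property. Let $S\subseteq\R^d$ be Lebesgue measurable. Assume that there are arbitrarily small $\delta>0$ such that, for all $x,y\in\R^d$, some $\cC^1$ diffeomorphism $g$ of $\R^d$ satisfies
\begin{enumerate}
\item $g(S)=S$ and $|g(x)-y|\le\delta$;
\item $\|Dg(z)^{\pm1}\|\le\delta^{-\eta}$ and $\|Dg(z)-Dg(z')\|\le\delta^{-\eta}|z-z'|^\theta$ for all $z,z'\in\R^d$.
\end{enumerate}
Then $S$ or its complement is null.
\end{theorem}

The distortion of $g$ is unbounded as $\delta\to0$, so one cannot just move a density point of $S$ to a density point of its complement. We use a counting argument instead. Over a long range of scales, the picture of $S$ near any point is a linear image of its picture near the origin, so it depends on only $d^2$ parameters. If $S$ were nontrivial, we could prescribe its density around a point at $2d^2+1$ scales independently, and these would be too many pictures. The statement is similar in spirit to the theorem of Repov\v{s}, Skopenkov and \v{S}\v{c}epin \cite{RSS} that $\cC^1$-homogeneous compact sets are submanifolds, which Wilkinson \cite{Wilkinson} applied to holonomies. We do not use that theorem.

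Section \ref{geometric} contains the estimates on leaves and holonomies; one proof is postponed to Appendix \ref{appendix}. Section \ref{algebraic} contains the Diophantine and homological tools. Theorem \ref{minimality} and Corollary \ref{C1} are proved in Section \ref{sec:min}, and Theorems \ref{zeroone} and \ref{main} in Section \ref{sec:erg}.

\section{Geometric Preliminaries}\label{geometric}

\subsection{Invariant Manifolds and Holonomies}

The first lemma collects standard consequences of the Hadamard--Perron theorem, applied to a globally $\cC^1$-small perturbation of a linear map. See \cite{HPS}, \cite[Theorem 6.2.8]{KH} and, for toral automorphisms, \cite{RH}.

\begin{lemma}\label{foliations}
Given $\beta$, let $f$ be sufficiently $\cC^1$-close to $A$. For $*=s,c,u,cs,cu$ there is a foliation $W^*$ of $\R^N$, tangent to the lift of the corresponding bundle of $f$ and invariant under $F$ and under integer translations, such that:
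\begin{enumerate}
\item $W^*(x)$ is parametrized by $\sigma^*(x,v)=x+v+\varphi^*(x,v)$, $v\in E^*$. Here $\varphi^*:\R^N\times E^*\to(E^*)^\perp$ is continuous, $\varphi^*(x,0)=0$, and $\varphi^*(x,\cdot)$ is $\cC^1$ and $\frac1{10}$-Lipschitz.
\item $W^s(x)\subseteq W^{cs}(x)$, $W^u(x)\subseteq W^{cu}(x)$ and $W^c(x)=W^{cs}(x)\cap W^{cu}(x)$.
\item Each of $W^s(x)\cap W^{cu}(y)$ and $W^u(x)\cap W^{cs}(y)$ is a single point, which depends continuously on $(x,y)$.
\item $F$ is $\lambda$-Lipschitz on the leaves of $W^s$ and $\mu$-Lipschitz on those of $W^{cs}$, for the distance of $\R^N$. The same holds for $F^{-1}$ on $W^u$ and $W^{cu}$. If $y\in W^c(x)$, then $|(F^{\pm1}x-F^{\pm1}y)^c|\le\mu|(x-y)^c|$.
\end{enumerate}
\end{lemma}

In the rest of this section $f\in\cU_\beta$. By item 1, the endpoints of a leg of length $L$ are at distance at most $2L$. Also, $p\mapsto p^c$ is a $\cC^1$ diffeomorphism from any center leaf onto $E^c$. We call it the \emph{center coordinate}.

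Each leg $(x,y)$ has a \emph{holonomy} $h:W^c(x)\to W^c(y)$. It is defined by $h(p)=W^s(p)\cap W^{cu}(y)$ for a stable leg, and by $h(p)=W^u(p)\cap W^{cs}(y)$ for an unstable one. Its inverse is the holonomy of $(y,x)$. The holonomy $h^\gamma$ of a path $\gamma$ is the composition of the holonomies of its legs.

The next two lemmas adapt estimates of \cite{RH} to a center that may not be isometric and to maps that are only $\cC^1$. We prove them for $W^s$ and $W^{cs}$. The other case follows by using $F^{-1}$ in place of $F$.

\begin{lemma}\label{drift}
\begin{enumerate}
\item There is $C_0>0$ such that $|(x-y)^u|\le C_0$ whenever $y\in W^{cs}(x)$, and $|(x-y)^s|\le C_0$ whenever $y\in W^{cu}(x)$.
\item If $L\ge1$ and $(x,y)$ is a leg of length at most $L$, then $|(x-y)^c|\le CL^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F=A+G$, for every $n\ge0$ we have
\[
x-y=A^{-n}(F^nx-F^ny)-\sum_{j=0}^{n-1}A^{-j-1}\big(G(F^jx)-G(F^jy)\big).
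\]
If $y\in W^{cs}(x)$, the unstable component of this identity gives
\[
|(x-y)^u|\le(\lambda\mu)^n|x-y|+\frac{2\|G\|_\infty}{1-\lambda}.
\]
Letting $n\to\infty$ proves item 1. For a stable leg of length at most $L$, the center component gives $|(x-y)^c|\le2L\lambda^n\mu^n+C\mu^n$. Take the least $n\ge 0$ with $L\lambda^n\le1$. Then $\mu^n\le\mu L^\beta$, and item 2 follows.
\end{proof}

\begin{lemma}\label{coarse}
Let $L\ge1$, let $h$ be the holonomy of a leg $(x,y)$ of length at most $L$, and let $p\in W^c(x)$.
\begin{enumerate}
\item The leg $(p,h(p))$ has length at most $L+2C_0$.
\item If $r\ge L^{-1}$ and $p'\in W^c_r(p)$, then $|(h(p)-h(p'))^c|\le CL^{4\beta}r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=h(p)$ and $q'=h(p')$. By Lemma \ref{drift}, both $|(p-x)^s|$ and $|(q-y)^s|$ are at most $C_0$. This gives item 1. Hence $|F^np-F^nq|$ and $|F^np'-F^nq'|$ are at most $CL\lambda^n$ for $n\geq0$, and
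\[
|(q-q')^c|\le\mu^n|(F^nq-F^nq')^c|\le\mu^n(\mu^nr+CL\lambda^n).
\]
Take the least $n\ge0$ with $\lambda^n\le L^{-2}$. Then $L\lambda^n\le r$ and $\mu^n\le\mu L^{2\beta}$, which gives item 2.
\end{proof}

When $f$ is $\cC^{1+\alpha}$ the holonomies are differentiable. Given $\alpha$, we fix $\alpha_0$ and $\theta$ such that
\begin{equation}\label{exponents}
0<\alpha_0<\alpha,\qquad \lambda^{1/2}<\tau^{\alpha_0},\qquad \theta=\alpha_0/2 .
\end{equation}
These exponents do not depend on $\beta$. Notice that $\lambda\mu=\lambda^{1-\beta}<\tau^{\alpha_0}$.

\begin{lemma}\label{smooth}
Let $\beta\le\alpha_0/8$ and let $f\in\cU_\beta$ be of class $\cC^{1+\alpha}$. Let $L\ge1$, and let $h:E^c\to E^c$ be the holonomy of a leg of length at most $L$, written in center coordinates. Then $h$ is a $\cC^1$ diffeomorphism and, for all $v,v'\in E^c$,
\[
\|Dh(v)^{\pm1}\|\le CL^{2\beta},\qquad \|Dh(v)-Dh(v')\|\le CL^{6\beta}|v-v'|^\theta .
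\]
\end{lemma}

The $\cC^{1+\text{H\"older}}$ regularity of such holonomies is known \cite{Brown}. Since the dependence on $L$ is essential for us, we give a proof in Appendix \ref{appendix}.

\subsection{Saturation}

For $x\in\R^N$ consider the continuous maps
\[
\pi^u_x(z)=W^u(z)\cap W^{cs}(x),\qquad \pi^s_x(z)=W^s(z)\cap W^{cu}(x),
\]
and their composition $\pi^{su}_x=\pi^s_x\circ\pi^u_x:\R^N\to W^c(x)$.

\begin{lemma}\label{projection}
The points $z,\pi^u_x(z),\pi^{su}_x(z)$ form a $(2,|z-x|+2C_0)$-path.
\end{lemma}

\begin{proof}
Let $z'=\pi^u_x(z)$ and $z''=\pi^{su}_x(z)$. By Lemma \ref{drift}, the vectors $(z'-x)^u$, $(z''-x)^s$ and $(z'-z)^s$ have norm at most $C_0$. So $|(z'-z)^u|\le|z-x|+C_0$ and $|(z''-z')^s|\le|z-x|+2C_0$.
\end{proof}

The next lemma reduces essential accessibility to a question about one center leaf.

\begin{lemma}\label{trace}
Let $f$ be as in Lemma \ref{smooth}, and let $X\subseteq\R^N$ be Lebesgue measurable and $su$-saturated. Then $X\cap W^c(0)$ is Lebesgue measurable in $W^c(0)$. If it is null in $W^c(0)$, then $X$ is null in $\R^N$.
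\end{lemma}

\begin{proof}
We drop the index $x=0$ from the projections. We claim that a Borel set $Z\subseteq W^c(0)$ is null if and only if $(\pi^{su})^{-1}(Z)$ is null.

Consider the map $\Theta:W^{cs}(0)\to E^c\times E^s$ given by $\Theta(z)=(\pi^s(z)^c,z^s)$. It is bijective, because stable leaves are graphs over $E^s$. Let $z,z'$ vary in a bounded part of $W^{cs}(0)$, and put
\[
w=W^s(z)\cap W^c(z'),\qquad \xi=|(z-w)^s|,\qquad \zeta=|(w-z')^c| .
\]
By Lemma \ref{foliations}, $|(z-z')^s|$ differs from $\xi$ by at most $\zeta/10$, and $|(z-z')^c|$ differs from $\zeta$ by at most $\xi/10$. So $|z-z'|$ is comparable to $\xi+\zeta$. Next, $\pi^s(z)=\pi^s(w)$, and the restriction of $\pi^s$ to $W^c(z')$ is the holonomy of a leg of bounded length. By Lemma \ref{smooth}, $|(\pi^s(z)-\pi^s(z'))^c|$ is comparable to $\zeta$. Therefore $|\Theta(z)-\Theta(z')|$ is also comparable to $\xi+\zeta$, and $\Theta$ is bi-Lipschitz on bounded sets.

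The set $Z'=W^{cs}(0)\cap(\pi^s)^{-1}(Z)$ is mapped by $\Theta$ onto $\{p^c:p\in Z\}\times E^s$. Hence $Z'$ is null in $W^{cs}(0)$ if and only if $Z$ is null. Each unstable leaf crosses $W^{cs}(0)$, and each plane $v+E^{cs}$ with $v\in E^u$, once and transversally. By absolute continuity of $W^u$ and Fubini's theorem, $Z'$ is null if and only if $(\pi^u)^{-1}(Z')=(\pi^{su})^{-1}(Z)$ is null. The claim is proved.

Now $X=(\pi^{su})^{-1}(X\cap W^c(0))$. Choose $\sigma$-compact sets $X_1\subseteq X$ and $X_2\subseteq\R^N\setminus X$ whose union has null complement. Their images under $\pi^{su}$ are $\sigma$-compact, and they lie in $W^c(0)\cap X$ and in $W^c(0)\setminus X$ respectively. By the claim, these images cover almost all of $W^c(0)$. So $X\cap W^c(0)$ is measurable. If it is null, we apply the claim to a null Borel set containing it.
\end{proof}

\section{Algebraic Preliminaries}\label{algebraic}

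This section does not involve the perturbation. We first construct lattices that are generated by vectors very close to $E^s\oplus E^u$. We then give a homological condition for the translates of a set by a lattice to cover $\R^N$.

\subsection{Diophantine Estimates}

The ergodicity of $A$ enters the proof through the following lemma.

\begin{lemma}\label{lattice}
There is $b\in(0,1/4)$, depending only on $A$, such that for $L$ large there are linearly independent vectors $n_1,\dots,n_N\in\Z^N$ with
\[
|n_i|\le L^{1/2}\qquad\text{and}\qquad|n_i^c|\le L^{-2b}.
\]
\end{lemma}

\begin{proof}
Let $p$ be a monic irreducible factor over $\Z$ of the characteristic polynomial of $A$, and let $U_p$ be the set of its roots of modulus one. By Kronecker's theorem, $\#U_p<\deg p$. In the space of real polynomials $Q$ of degree less than $\deg p$, consider the open convex symmetric set defined by $|Q(\zeta)|<1$ for all $\zeta\in U_p$. It is invariant under the addition of real multiples of $\prod_{\zeta\in U_p}(x-\zeta)$, so it has infinite volume. By Minkowski's theorem it contains a nonzero polynomial $Q_p$ with integer coefficients. As $p$ is irreducible, $Q_p$ vanishes at no root of $p$.

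Letting $p$ and $p'$ range over the distinct irreducible factors, set
\[
Q=\sum_p Q_p^{\,k}\prod_{p'\ne p}p'\in\Z[x].
\]
At a root $\xi$ of $p$ we have $Q(\xi)=Q_p(\xi)^k\prod_{p'\ne p}p'(\xi)\ne0$. We fix $k$ so large that $|Q(\xi)|<1$ for all eigenvalues $\xi$ of modulus one. Then $Q(A)$ is a nonsingular integer matrix that preserves the splitting, and its restriction to $E^c$ has spectral radius less than $1$.

Choose $\rho>1$ larger than the spectral radius of $Q(A)$, and then $b\in(0,1/4)$ such that $\rho^{-4b}$ is larger than the spectral radius of $Q(A)|_{E^c}$. These choices do not involve the norm. For large $\ell$, the columns $n_i$ of $Q(A)^\ell$ satisfy $|n_i|\le\rho^\ell$ and $|n_i^c|\le\rho^{-4b(\ell+1)}$. It remains to take $\ell$ with $\rho^\ell\le L^{1/2}<\rho^{\ell+1}$.
\end{proof}

\subsection{A Homological Covering Criterion}

Here and in Section \ref{sec:min}, $H_k$ is unreduced singular homology with coefficients in $\FF$. We set
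\[
J=N(N+3).
\]

\begin{proposition}\label{covering}
Let $n_1,\dots,n_N$ be a basis of $\R^N$ and let $\Gamma$ be the lattice that it generates. Let $m\ge1$ be an integer and $\Pi=\{\sum_ik_in_i: k_i\in\Z,\ 0\le k_i\le m\}$. Let $V_0,\dots,V_J$ be nonempty subsets of $\R^N$ such that, for every $j<J$:
\begin{enumerate}
\item $V_j+\Pi\subseteq V_{j+1}$, and in particular $V_j\subseteq V_{j+1}$;
\item for every $k\ge0$, the map $H_k(V_j)\to H_k(V_{j+1})$ induced by the inclusion has rank at most $2^{-N}m$.
\end{enumerate}
Then $V_J+\Gamma=\R^N$.
\end{proposition}

For $N=1$ this is the pigeonhole principle: two of the points $x,x+n_1,\dots,x+mn_1$, with $x\in V_0$, lie in the same path component of $V_2$. In general we replace the pigeonhole principle by linear dependence between the translates of a cycle, and we keep track of the resulting relations with a Koszul complex.

\begin{proof}
Let $R=\FF[t_1^{\pm1},\dots,t_N^{\pm1}]$ be the group ring of $\Gamma$. It acts on the singular chain complex $\cS_*(\R^N)$, with $t_i$ acting as the translation by $n_i$. The letter $I$ will denote subsets of $\{1,\dots,N\}$.

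\smallskip
\emph{Step 1: construction of chains.} We show, by induction on $k=0,\dots,N$, that there are
\begin{itemize}
\item nonzero polynomials $p_i\in\FF[t_i]$, for $i=1,\dots,N$, with $p_i(1)=0$ and $\deg p_i\le(k+1)m$,
\item singular $|I|$-chains $c_I$ in $V_{k(N+3)}$, for $|I|\le k$,
\end{itemize}
such that $c_\emptyset$ is a single point and
\begin{equation}\label{koszul}
\partial c_I=\sum_{i\in I}p_i\,c_{I\setminus\{i\}} .
\end{equation}
For $k=0$ we take $p_i=t_i-1$ and any point of $V_0$.

Suppose that these data are given for some $k<N$, and put $j=k(N+3)$. For $|I|=k+1$, let $z_I$ be the right hand side of \eqref{koszul}. It is a $k$-cycle: this is trivial for $k=0$, and for $k>0$ each term $p_ip_{i'}c_{I\setminus\{i,i'\}}$ occurs twice in $\partial z_I$. By hypothesis 1, $z_I$ is supported in $V_{j+k+1}$.

Fix $i$. For $0\le\ell\le m$ the cycles $t_i^\ell z_I$ are supported in $V_{j+k+2}$. By hypothesis 2, the $m+1$ vectors
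\[
\big([t_i^\ell z_I]\big)_{|I|=k+1}\in\bigoplus_{|I|=k+1}H_k(V_{j+k+3}),\qquad \ell=0,\dots,m,
\]
lie in a subspace of dimension at most $\binom N{k+1}2^{-N}m\le m$. So they are linearly dependent. In other words, there is a nonzero $q_i\in\FF[t_i]$ of degree at most $m$ such that all the cycles $q_iz_I$ are boundaries in $V_{j+k+3}$.

Put $q_I=\prod_{i\in I}q_i$, with $q_\emptyset=1$. Each monomial of $q_I$ is a translation by an element of $\Pi$. For $|I|=k+1$ and $i\in I$, the cycle $q_Iz_I=q_{I\setminus\{i\}}\,q_iz_I$ is therefore the boundary of a chain $c'_I$ in $V_{j+k+4}$. For $|I|\le k$ we set $c'_I=q_Ic_I$. Finally we set $p'_i=q_ip_i$. For every $I$ with $|I|\le k+1$ we get
\[
\partial c'_I=q_I\sum_{i\in I}p_i\,c_{I\setminus\{i\}}=\sum_{i\in I}p'_i\,c'_{I\setminus\{i\}} .
\]
Since $j+k+4\le(k+1)(N+3)$, the induction is complete.

\smallskip
\emph{Step 2: the top chain covers the torus.} Take the data for $k=N$. Suppose that some point $y$ is not in $V_J+\Gamma$. Then all the chains $c_I$ lie in the $\Gamma$-invariant set $Y=\R^N\setminus(y+\Gamma)$.

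Let $\cK$ be the Koszul complex of $p_1,\dots,p_N$. This is the free $R$-module with generators $e_I$ of degree $|I|$ and differential $\partial e_I=\sum_{i\in I}p_ie_{I\setminus\{i\}}$. Since $p_i(1)=0$, evaluation at $t_1=\dots=t_N=1$ is an augmentation $\cK\to\FF$. Let $\cK'$ be the Koszul complex of $t_1-1,\dots,t_N-1$, with generators $e'_I$. It is the cellular chain complex of the tiling of $\R^N$ by the fundamental parallelepipeds of $\Gamma$. Thus both $\cK'$ and $\cS_*(\R^N)$ are free resolutions of the trivial $R$-module $\FF$.

We have two $R$-linear chain maps that preserve the augmentations:
\begin{align*}
\phi&:\cK\to\cK',& \phi(e_I)&=\Big(\prod_{i\in I}\frac{p_i}{t_i-1}\Big)e'_I,\\
\psi&:\cK\to\cS_*(Y)\subseteq\cS_*(\R^N),& \psi(e_I)&=c_I .
\end{align*}
By the comparison theorem for resolutions \cite[Chapter I, \S7]{KBrown}, there is an augmentation preserving $R$-linear chain map $\iota:\cS_*(\R^N)\to\cK'$. By the same theorem $\iota\circ\psi$ is chain homotopic to $\phi$ over $R$, because $\cK$ is free and $\cK'$ is a resolution.

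We now tensor over $R$ with
\[
\bar R=R/(p_1,\dots,p_N)=\bigotimes_{i=1}^N\FF[t_i^{\pm1}]/(p_i)
\]
and look at homology in degree $N$. The complex $\cS_*(Y)\otimes_R\bar R$ computes the homology of the punctured torus $Y/\Gamma$ with local coefficients in $\bar R$. This homology vanishes in degree $N$, since $Y/\Gamma$ is homotopy equivalent to a complex of dimension $N-1$. So $\iota\circ\psi$, and hence $\phi$, induces the zero map in degree $N$.

On the other hand, $e_{\{1,\dots,N\}}\otimes1$ is a cycle of $\cK\otimes_R\bar R$, and $\phi$ maps it to
\[
e'_{\{1,\dots,N\}}\otimes\prod_{i=1}^N\frac{p_i}{t_i-1}.
\]
Each factor $p_i/(t_i-1)$ is nonzero in $\FF[t_i^{\pm1}]/(p_i)$, because $t_i-1$ is not a unit of $\FF[t_i^{\pm1}]$. So their product is nonzero in $\bar R$. As $\cK'$ vanishes in degree $N+1$, this cycle is not a boundary. This is a contradiction.
\end{proof}

\section{Proof of the Minimality Criterion}\label{sec:min}

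With $b$ from Lemma \ref{lattice} and $J=N(N+3)$, we set
\[
K=2J,\qquad a=\frac b{8d},\qquad \beta_0=\frac a{5K}.
\]
Let $\beta\le\beta_0$ and $f\in\cU_\beta$. Fix $x\in\R^N$ and a large $L$.

\subsection{The structure of the reachable sets}

Let $n_1,\dots,n_N$ be given by Lemma \ref{lattice}, let $\Gamma\subseteq\Z^N$ be the lattice that they generate, and let $m=\lfloor L^b\rfloor$. For $0\le j\le J$ put
\[
\Pi_j=\Big\{\sum_ik_in_i: k_i\in\Z,\ 0\le k_i\le jm\Big\},\qquad L_j=(5J)^jL,\qquad r_j=(j+1)L^{-2a}.
\]
For $L$ large we have $r_J\le1$, and every $n\in\Pi_J$ satisfies
\begin{equation}\label{box}
|n|\le NJL^{b+1/2}\le L,\qquad |n^c|\le NJL^{-b}\le1 .
\end{equation}
We define
\[
V_j=\big\{\text{endpoints of the $(2j,L_j)$-paths that start in }W^c_{r_j}(x)+\Pi_j\big\}.
\]
These sets contain $x$. The foliations are invariant under integer translations, so
\begin{equation}\label{translates}
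V_j+\Pi_1\subseteq V_{j+1}.
\end{equation}

\begin{lemma}\label{rank}
For $L$ large, $j<J$ and $k\ge0$, the map $H_k(V_j)\to H_k(V_{j+1})$ has rank at most $CL^{b/2}$.
\end{lemma}

\begin{proof}
We show that, up to homotopy, the inclusion of $V_j$ in $V_{j+1}$ factors through a small polyhedron.

Let $z\in V_j$ be the endpoint of a $(2j,L_j)$-path that starts at $z_0\in W^c_{r_j}(x+n)$, where $n\in\Pi_j$. By \eqref{box},
\[
|z-x|\le L+2+4jL_j\le4JL_j .
\]
Appending the two legs of Lemma \ref{projection}, we obtain a $(2j+2,\,4JL_j+2C_0)$-path $\gamma_z$ from $z_0$ to $\pi^{su}_x(z)$. We may assume that $L\ge4C_0$, so that $4JL_j+4C_0\le L_{j+1}$.

Write $z'=\pi^u_x(z)$ and $z''=\pi^{su}_x(z)$. Move $z$ first along $t\mapsto\sigma^u(z,t(z'-z)^u)$ and then along $t\mapsto\sigma^s(z',t(z''-z')^s)$, with $t\in[0,1]$. This motion depends continuously on $z$, and each intermediate point is the endpoint of a $(2j+2,L_{j+1})$-path from $z_0$. Hence the inclusion $V_j\to V_{j+1}$ is homotopic, inside $V_{j+1}$, to $\pi^{su}_x|_{V_j}$.

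Applying Lemma \ref{drift} to the legs of $\gamma_z$, and using \eqref{box}, we find
\[
|(\pi^{su}_x(z)-x)^c|\le2+KCL_J^\beta\le CL^\beta .
\]
Identify $W^c(x)$ with $E^c$ through the center coordinate, and divide it by a grid of closed cubes of diameter $\varepsilon=L^{-3a}$. Let $P$ be the union of the cubes that meet $\pi^{su}_x(V_j)$. It is a finite cubical complex, and the number of its cells is at most
\[
C(L^{\beta}/\varepsilon)^d\le CL^{4ad}=CL^{b/2}.
\]

We check that $P\subseteq V_{j+1}$. A point $p\in P$ belongs to $W^c_\varepsilon(\pi^{su}_x(z))$ for some $z\in V_j$. Apply to $p$, one after the other, the holonomies of the legs of $\gamma_z$ traversed backwards. By item 1 of Lemma \ref{coarse}, we get a $(2j+2,L_{j+1})$-path that joins a point $p_0\in W^c(z_0)$ to $p$. Since $\varepsilon\ge L_J^{-1}$ and $4K\beta<a$, item 2 of the same lemma gives, for $L$ large,
\[
|(p_0-z_0)^c|\le(CL_J^{4\beta})^K\varepsilon\le L^{-2a}.
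\]
Thus $p_0\in W^c_{r_{j+1}}(x+n)$, and $p\in V_{j+1}$.

It follows that $H_k(V_j)\to H_k(V_{j+1})$ factors through $H_k(P)$. The dimension of this space is at most the number of cells of $P$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{minimality}]
For $L$ large we have $CL^{b/2}\le2^{-N}m$. By \eqref{translates} and Lemma \ref{rank}, Proposition \ref{covering} applies and gives $V_J+\Gamma=\R^N$. So every $y\in\R^N$ is joined by a $(K,L_J)$-path to a point of $W^c_{r_J}(x)+\Z^N$. For $L$ large, $r_J=(J+1)L^{-2a}\le L_J^{-a}$. None of the conditions imposed on $L$ depends on $x$, and $L_J=(5J)^JL$ takes all large values. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The density of the accessibility classes is immediate from Theorem \ref{minimality}. Transitivity follows by an argument of Brin \cite{Brin}, which we recall, working on $\T^N$.

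Let $U$ be a nonempty open invariant set, and let $O$ be the open set of points whose stable leaf meets $U$. If $y\in O$ is forward recurrent and $y'\in W^s(y)\cap U$, then the forward orbit of $y'$ accumulates on $y$, so $y\in\overline U$. Forward recurrent points are dense by Poincar\'e's theorem. Hence $\overline U=\overline O$, and this set is a union of stable leaves by the continuity of $W^s$. In the same way it is a union of unstable leaves. It therefore contains an accessibility class, and $\overline U=\T^N$.
\end{proof}

\section{Proof of Stable Ergodicity}\label{sec:erg}

\subsection{The zero-one law}

In this subsection we prove Theorem \ref{zeroone}, with
\[
k=2d^2+1,\qquad \eta=\min\Big\{\frac\theta{16},\frac1{20k}\Big\}.
\]
Here the constants $C$ depend only on $d$. Assume, for a contradiction, that both $S$ and its complement have positive measure. Take a very small $\delta$ for which the hypothesis holds, and put $T=\delta^{-\eta}$. Thus $T$ is as large as we wish. Let
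\[
\mathcal M=\{M\in GL(d,\R):\|M^{\pm1}\|\le T\}.
\]

Fix a smooth probability density $\chi$ supported in the unit ball of $\R^d$. For $x\in\R^d$, $M\in GL(d,\R)$ and $r>0$, define
\[
\omega(x,M)=\int\mathbf 1_S(x+Mz)\,\chi(z)\,dz,\qquad \omega_r(x)=\omega(x,r\,\mathrm{Id}).
\]
These are smoothed densities of $S$ in an ellipsoid and in a ball centered at $x$.

\begin{lemma}\label{transfer}
\begin{enumerate}
\item For all $x,x'\in\R^d$ and $M,M'\in GL(d,\R)$,
\[
|\omega(x,M)-\omega(x',M')|\le C\|M^{-1}\|\big(|x-x'|+\|M-M'\|\big).
\]
\item For all $x,y\in\R^d$ there is $M\in\mathcal M$ such that
\[
|\omega_r(x)-\omega(y,rM)|\le CT^{-2}\qquad\text{for every }r\in[\delta^{1/2},\delta^{1/4}].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be a $\cC^1$ diffeomorphism of $\R^d$ such that $|\psi(z)-z|\le\varepsilon$ and $\|D\psi(z)-\mathrm{Id}\|\le\varepsilon$ on the unit ball. We claim that, for every measurable $\phi:\R^d\to[0,1]$,
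\begin{equation}\label{TV}
\Big|\int(\phi\circ\psi)\,\chi-\int\phi\,\chi\Big|\le C\varepsilon .
\end{equation}
We may assume $\varepsilon\le1$. A change of variables gives $\int\phi\chi=\int(\phi\circ\psi)\tilde\chi$, where $\tilde\chi=(\chi\circ\psi)|\det D\psi|$. The function $\tilde\chi$ is a probability density, and $|\tilde\chi-\chi|\le C\varepsilon$ on the unit ball. So its mass outside the ball is at most $C\varepsilon$, and $\|\tilde\chi-\chi\|_{L^1}\le C\varepsilon$. This proves \eqref{TV}.

Item 1 is \eqref{TV} with $\phi(z)=\mathbf 1_S(x+Mz)$ and $\psi(z)=M^{-1}(x'-x+M'z)$.

For item 2, take the diffeomorphism $g$ that the hypothesis associates with $x$ and $y$, and let $M=Dg(x)\in\mathcal M$. Put
\[
\phi(z)=\mathbf 1_S(y+rMz),\qquad \psi(z)=(rM)^{-1}\big(g(x+rz)-y\big).
\]
Since $g(S)=S$, we have $\phi(\psi(z))=\mathbf 1_S(x+rz)$. Since $\eta\le\theta/16$, for $|z|\le1$ we have
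\[
|\psi(0)|\le\frac{T\delta}r\le T\delta^{1/2}\le T^{-2},\qquad \|D\psi(z)-\mathrm{Id}\|\le T^2r^\theta\le T^2\delta^{\theta/4}\le T^{-2}.
\]
So \eqref{TV} applies with $\varepsilon=2T^{-2}$.
\end{proof}

It is important that the matrix in item 2 does not depend on $r$. We will use the $k$ scales
\[
\rho_j=\delta^{1/4}T^{-5j},\qquad j=1,\dots,k .
\]
Since $5k\eta\le1/4$, both $\rho_j$ and $T^2\rho_j$ belong to $[\delta^{1/2},\delta^{1/4}]$. We first show that the density of $S$ oscillates near every point, at each of these scales.

\begin{lemma}\label{oscillation}
If $\delta$ is small enough, then for every $y\in\R^d$ and every $j$, the function $\omega_{\rho_j}$ takes all the values of $[\frac14,\frac34]$ on the closed ball of center $y$ and radius $T^3\rho_j$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_j$ and $r=T^2\rho$. Let $x$ be a Lebesgue density point of $S$, chosen independently of $\delta$. Since $r\le\delta^{1/4}$, we have $\omega_r(x)\ge\frac9{10}$ when $\delta$ is small. By item 2 of Lemma \ref{transfer}, there is $M\in\mathcal M$ with $\omega(y,rM)\ge\frac9{10}-CT^{-2}$. Fubini's theorem and item 1 of the same lemma give
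\[
\int\omega_\rho(y+rMz)\,\chi(z)\,dz=\int\omega(y+\rho w,rM)\,\chi(w)\,dw\ge\omega(y,rM)-\frac{CT\rho}r .
\]
The last term equals $C/T$, so the right hand side exceeds $\frac34$ for small $\delta$. Hence $\omega_\rho>\frac34$ at some point $y+rMz$ with $|z|\le1$. This point is within $Tr=T^3\rho$ of $y$.

The complement of $S$ satisfies the same assumptions, so the same ball contains a point where $\omega_\rho<\frac14$. As $\omega_\rho$ is continuous, the lemma follows.
\end{proof}

Next, the densities at the $k$ scales can be prescribed independently.

\begin{lemma}\label{prescribe}
If $\delta$ is small enough, then for every $(v_1,\dots,v_k)\in[\frac14,\frac34]^k$ there is $x\in\R^d$ such that $|\omega_{\rho_j}(x)-v_j|\le CT^{-2}$ for all $j$.
\end{lemma}

\begin{proof}
Start from $x_0=0$. Using Lemma \ref{oscillation}, choose successively points $x_j$ with $|x_j-x_{j-1}|\le T^3\rho_j$ and $\omega_{\rho_j}(x_j)=v_j$. The point $x=x_k$ satisfies
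\[
|x-x_j|\le\sum_{i>j}T^3\rho_i\le2T^{-2}\rho_j .
\]
By item 1 of Lemma \ref{transfer}, $\omega_{\rho_j}$ is $C\rho_j^{-1}$-Lipschitz. This gives the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeroone}]
Consider the map
\[
\Phi:\mathcal M\to\R^k,\qquad \Phi(M)=\big(\omega(0,\rho_1M),\dots,\omega(0,\rho_kM)\big).
\]
Given $v\in[\frac14,\frac34]^k$, take $x$ from Lemma \ref{prescribe} and apply item 2 of Lemma \ref{transfer} with $y=0$. We obtain $M\in\mathcal M$ with $|\Phi(M)-v|\le CT^{-2}$.

By item 1 of Lemma \ref{transfer}, $\Phi$ is $CT$-Lipschitz. The set $\mathcal M$ lies in a ball of radius $T$ in a space of dimension $d^2$, so it is a union of at most $CT^{4d^2}$ sets of diameter at most $T^{-3}$. The image of each of them has diameter at most $CT^{-2}$. Therefore the cube $[\frac14,\frac34]^k$ is covered by at most $CT^{4d^2}$ balls of radius $CT^{-2}$. Comparing volumes,
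\[
2^{-k}\le CT^{4d^2-2k}=CT^{-2}.
\]
This is false when $\delta$ is small enough.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
We fix the constants in the following order. The numbers $K$, $a$ and $\beta_0$ come from Theorem \ref{minimality}, and depend only on $A$. The exponents $\alpha_0$ and $\theta$ come from \eqref{exponents}, and depend only on $A$ and $\alpha$. Then Theorem \ref{zeroone} gives $\eta=\eta(d,\theta)$. Finally we choose
\[
0<\beta<\min\Big\{\beta_0,\ \frac{\alpha\alpha_0}8,\ \frac{a\eta}{12K}\Big\}
\]
and set $\cU=\cU_\beta$. Let $f\in\cU$ be of class $\cC^{1+\alpha}$.

Let $X\subseteq\R^N$ be the preimage of a measurable $su$-saturated subset of $\T^N$. It is $su$-saturated and $\Z^N$-invariant. By Lemma \ref{trace}, the set
\[
S=\{p^c:p\in X\cap W^c(0)\}\subseteq E^c
\]
is measurable. We identify $E^c$ isometrically with $\R^d$ and check the hypothesis of Theorem \ref{zeroone}, for $\delta=L^{-a}$ with $L$ large.

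Let $v,w\in E^c$, and let $y,x\in W^c(0)$ be the points with $y^c=v$ and $x^c=w$. By Theorem \ref{minimality}, there is a $(K,L)$-path $\gamma$ from $y$ to a point of $W^c_\delta(x)+n$, for some $n\in\Z^N$. The map $p\mapsto h^\gamma(p)-n$ is a bijection of $W^c(0)$ that preserves $X\cap W^c(0)$ and its complement. Let $g:E^c\to E^c$ be this map in the center coordinate. Then $g(S)=S$ and $|g(v)-w|\le\delta$.

The map $g$ is a composition of at most $K$ holonomies of legs, followed by a translation. By Lemma \ref{smooth}, the derivative of each of these holonomies, its inverse, and its $\theta$-H\"older constant are bounded by $\Lambda=CL^{6\beta}\ge1$. The chain rule gives
\[
\|Dg(z)^{\pm1}\|\le\Lambda^K,\qquad \|Dg(z)-Dg(z')\|\le K\Lambda^{2K}|z-z'|^\theta .
\]
Since $12K\beta<a\eta$, for $L$ large we have $K\Lambda^{2K}\le L^{a\eta}=\delta^{-\eta}$.

By Theorem \ref{zeroone}, $S$ or its complement is null. By Lemma \ref{trace}, applied to $X$ or to its complement, one of these two sets is null in $\R^N$. Hence $f$ is essentially accessible.

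Finally, $\lambda\mu<\tau^{\alpha_0}$ by \eqref{exponents}, and $\mu^2\lambda^{\alpha\alpha_0}=\lambda^{\alpha\alpha_0-2\beta}<1$. If $f$ preserves the volume, Theorem \ref{BWB} shows that it is ergodic and has the Kolmogorov property.
\end{proof}

\begin{remark}
The H\"older norm of $Df$ only affects the constants $C$, and these are absorbed by taking $L$ large. This is why a $\cC^1$-neighborhood is enough.
\end{remark}

\appendix

\section{Holonomies along long legs}\label{appendix}

We prove Lemma \ref{smooth}. As in \cite{Brown}, we approximate the holonomy by iterating forward, projecting linearly from one center leaf to the other, and iterating back. By symmetry it is enough to treat a stable leg $(x,y)$. We use the same letter for a map between center leaves and for its expression in center coordinates.

\smallskip
\emph{The center cocycle.} Let $B(z)\in GL(E^c)$ be the derivative at $z$ of $F:W^c(z)\to W^c(Fz)$, in center coordinates. It is obtained by lifting a vector of $E^c$ to $T_zW^c(z)$, applying $DF(z)$ and projecting to $E^c$. By Lemma \ref{foliations}, $\|B(z)^{\pm1}\|\le\mu$. The functions $B^{\pm1}$ are $\Z^N$-periodic. They are $\alpha_0$-H\"older, because $DF$ and the center bundle are (Section \ref{ph}). Put $B_n(z)=B(F^{n-1}z)\cdots B(z)$.

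Suppose that $z'\in W^c(z)$, and that $|(z-z')^c|\le\rho$ or $|(F^nz-F^nz')^c|\le\rho$. In both cases $|F^jz-F^jz'|\le2\mu^n\rho$ for $0\le j\le n$. Changing one factor at a time, and using $n\le C\mu^n$, we get
\begin{equation}\label{cocycle}
\|B_n(z)^{\pm1}-B_n(z')^{\pm1}\|\le Cn\mu^n(\mu^n\rho)^{\alpha_0}\le C\mu^{3n}\rho^{\alpha_0}.
\end{equation}

\smallskip
\emph{The derivative.} Let $p\in W^c(x)$ and $q=h(p)$. By Lemma \ref{coarse}, $|F^np-F^nq|\le CL\lambda^n$ for $n\ge0$. Define $\Delta_n(p)=B_n(q)^{-1}B_n(p)$. Then
\[
\Delta_{n+1}(p)-\Delta_n(p)=B_n(q)^{-1}\big(B(F^nq)^{-1}B(F^np)-\mathrm{Id}\big)B_n(p),
\]
which has norm at most $C\mu^{2n}(L\lambda^n)^{\alpha_0}$. Since $\beta\le\alpha_0/8$, we have $\mu^4\lambda^{\alpha_0}<1$. So $\Delta_n$ converges uniformly to a continuous function $\Delta$, and
\begin{equation}\label{tail}
\|\Delta(p)-\Delta_n(p)\|\le C\mu^{2n}(L\lambda^n)^{\alpha_0}.
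\end{equation}

Let $h_n(p)$ be the point $q_n\in W^c(y)$ with $(F^nq_n)^c=(F^np)^c$. The map $h_n$ is $\cC^1$, with derivative $B_n(q_n)^{-1}B_n(p)$. We have $|(F^nq_n-F^nq)^c|\le CL\lambda^n$. Hence, by Lemma \ref{foliations} and \eqref{cocycle},
\[
|(q_n-q)^c|\le CL(\lambda\mu)^n,\qquad \|Dh_n(p)-\Delta_n(p)\|\le C\mu^{4n}(L\lambda^n)^{\alpha_0}.
\]
Both bounds tend to zero uniformly in $p$. Therefore $h$ is $\cC^1$ and $Dh=\Delta$.

Take the least $n\ge0$ with $L\lambda^n\le1$. Then \eqref{tail} gives $\|Dh\|\le C\mu^{2n}\le CL^{2\beta}$. The same argument applies to $h^{-1}$, which is the holonomy of $(y,x)$. This proves the first estimate of the lemma.

\smallskip
\emph{The H\"older bound.} Let $p,p'\in W^c(x)$ and $r=|(p-p')^c|>0$. If $r\ge1$, the second estimate follows from the first. So let $r<1$, and take the least $n\ge0$ with $L\lambda^n\le r$. Then $\mu^n\le\mu(L/r)^\beta$. By the first estimate, $|(h(p)-h(p'))^c|\le CL^{2\beta}r$. Applying \eqref{cocycle} to the pairs $p,p'$ and $h(p),h(p')$, we obtain
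\[
\|\Delta_n(p)-\Delta_n(p')\|\le C\mu^{4n}L^{2\beta}r^{\alpha_0}.
\]
Together with \eqref{tail}, this gives
\[
\|Dh(p)-Dh(p')\|\le C\mu^{4n}L^{2\beta}r^{\alpha_0}\le CL^{6\beta}r^{\alpha_0-4\beta}\le CL^{6\beta}r^\theta ,
\]
because $\alpha_0-4\beta\ge\alpha_0/2=\theta$. \qed

\end{document}
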